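\documentclass{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage[colorlinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Var}{Var}

\title{Flatness and roughness for one-phase Bernoulli problems\\ with random discontinuous weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

We consider the one-phase Bernoulli problem in the plane, with a bounded discontinuous weight sampled independently on the cells of a square lattice. Above a random radius, every minimizer satisfies an improvement of flatness with an error of order $r^{1/3}$ at scale $r$, and no minimizer is flatter than this. Both bounds hold up to powers of $\log r$. The jumps of the weight need not be small, and the boundary datum is arbitrary and may depend on the weight. It follows that the free boundary deviates from a straight line by $r^{1/3+o(1)}$ on mesoscopic scales. This is the roughness exponent predicted in the 1980s for a contact line in equilibrium on a disordered surface.\\

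\noindent{\footnotesize \textbf{AMS-Subject Classification} 35R35, 35B27, 60K37.}

\tableofcontents

\section{Introduction}

This paper concerns the free boundaries of the minimizers of
\[
J_Q(u,D)=\int_D\Big(|\nabla u|^2+Q(x)1_{\{u>0\}}\Big)\,dx,\qquad D\subset\R^2,
\]
when the weight is measurable and satisfies only
\begin{equation}\label{e:bounds}
\Lambda^{-1}\le Q\le\Lambda .
\end{equation}
A nonnegative $u\in H^1(D)$ is a \emph{minimizer in $D$} if $J_Q(u,D)\le J_Q(v,D)$ whenever $v-u\in H^1_0(D)$. We write $\Omega_u=\{u>0\}$ and $\Gamma_u=\partial\Omega_u\cap D$. Given a unit vector $e$ and $H\ge0$, we call $u$ \emph{$(e,H)$-flat} in a set if
\[
(x\cdot e-H)^+\le u(x)\le(x\cdot e+H)^+
\]
there. We denote by $\Fl(u,r)$ the infimum of the $H$ for which $u$ is $(e,H)$-flat in $B_r$ for some $e$.

For H\"older continuous weights, the regularity of $\Gamma_u$ rests on an improvement of flatness \cite{AC,DS}; see \cite{Ve,FR} for accounts of the theory. Ferreri and Velichkov \cite{FV} treated weights that jump across a $C^{1,\alpha}$ interface. They also showed that no improvement of flatness holds for all weights satisfying \eqref{e:bounds}, even when $\Lambda$ is close to $1$. We prove that it does hold at large scales for almost every weight in a natural random class, and we find the exponent of the error.

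Let $\square=[0,1)^2$, and let $(Q_z)_{z\in\Z^2}$ be independent, identically distributed random elements of $L^1(\square)$ satisfying \eqref{e:bounds}. We consider the weight
\begin{equation}\label{e:model}
Q(z+x)=Q_z(x)\quad(z\in\Z^2,\ x\in\square),\qquad\text{with}\qquad \EE\int_\square Q_0\,dx=1 .
\end{equation}
The last condition is a normalization, obtained by multiplying $u$ by a constant. The two main results are the following.

\begin{theorem}[Improvement of flatness]\label{t:upper}
Let $Q$ be as in \eqref{e:model} and let $\alpha\in(0,1)$. There are $C=C(\Lambda,\alpha)$ and a random radius $r_*\ge2$, with
\begin{equation}\label{e:tail}
\PP(r_*>s)\le C\exp\big(-(\log s)^4/C\big)\qquad\text{for every } s\ge1,
\end{equation}
such that the following holds. If $u$ is a minimizer in $B_R$ and $\Gamma_u\cap\overline{B_1}\neq\emptyset$, then
\[
\Fl(u,r)\le C\Big(\frac rR\Big)^{1+\alpha}\min\{\Fl(u,R),R\}+C\,r^{1/3}(\log r)^5
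\qquad\text{for every } r\in[r_*,R/2].
\]
\end{theorem}

\begin{theorem}[No minimizer is flatter]\label{t:lower}
Suppose in addition that $\varsigma^2:=\Var\big(\int_\square Q_0\,dx\big)>0$. There is a random radius $r_*\ge2$ satisfying \eqref{e:tail}, with $C=C(\Lambda,\varsigma)$, such that for every $r\ge r_*$ and every minimizer $u$ in $B_r$,
\[
\Fl(u,r)\ge r^{1/3}(\log r)^{-3}.
\]
\end{theorem}

Together, the two theorems determine the size of the oscillations of the free boundary. Let $W(u,r)$ be the width of the thinnest strip containing $\Gamma_u\cap B_r$.

\begin{corollary}[Roughness exponent]\label{c:rough}
Let $\varsigma>0$ and $\theta\in(0,3/5)$. There are $C=C(\Lambda,\varsigma,\theta)$ and a random radius $r_*\ge2$ satisfying \eqref{e:tail} such that every minimizer $u$ in $B_R$ with $\Gamma_u\cap\overline{B_1}\neq\emptyset$ satisfies
\[
r^{1/3}(\log r)^{-8}\le W(u,r)\le C\,r^{1/3}(\log r)^5\qquad\text{for every } r\in[r_*,R^\theta].
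\]
\end{corollary}

\begin{remark}[On the range of scales]
The same statements hold around each $z\in\Z^2$, with a radius $r_*(z)$ of the same law. With probability at least $1-CR^{-10}$, we have $r_*(z)\le\exp(C(\log R)^{1/4})$ for all $z\in\Z^2\cap B_R$. For a minimizer in $B_{2R}$, the corollary then applies near every point of $\Gamma_u\cap B_{R/2}$ and at all scales between $R^{o(1)}$ and $R^\theta$. The number $3/5$ appears because an arc of curvature $1/R$ leaves its tangent by about $r^2/R$, which exceeds $r^{1/3}$ when $r>R^{3/5}$.
\end{remark}

\begin{remark}[Two-valued weights]
Place a disc of radius $1/4$ at the center of each cell, independently with probability $p\in(0,1)$. Let $Q$ take one value on the discs and a different value elsewhere. This weight has a smooth jump interface, so \cite{FV} describes $\Gamma_u$ at scales below $1$. The results above describe it at large scales. Random checkerboards are also of the form \eqref{e:model}.
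\end{remark}

\begin{remark}[What is not proved]
We make no claim that the powers of $\log r$ are optimal. The proof of Lemma \ref{l:net} is two-dimensional, and we do not treat higher dimensions.
\end{remark}

\subsection{The roughness of contact lines}

The functional $J_Q$ is the small-slope energy of a liquid film of height $u$ on a surface of variable wettability, and $\Gamma_u$ is its contact line. Joanny and de Gennes \cite{JdG} observed that displacing the line by $h$ over a length $r$ costs an energy of order $h^2$, independently of $r$. A random weight contributes about $\sqrt{rh}$ over the swept area. Balancing the two terms as in \cite{IM} predicts $h\sim r^{1/3}$; see \cite{dG,RJ,HM}. These derivations are heuristic and replace the free boundary by a graph with a quadratic energy. To our knowledge, the exponent had not been proved for the Bernoulli problem.

For periodic weights, homogenization is studied in \cite{CL,CM}, and large-scale regularity of minimizers in \cite{Fe,AF}. Periodic weights are the deterministic case of \eqref{e:model}, so Theorem \ref{t:upper} applies to them too. Formulating regularity above a random radius is an idea from quantitative stochastic homogenization \cite{AS}.

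Roughness exponents have been established for random height functions with a quadratic gradient energy \cite{DEHP,DEP,OPW}. We borrow a central idea from Dembin, Elboim, Hadas and Peled \cite{DEHP}: shift the surface and the disorder together, and use the concentration of the minimal energy. In their setting the shift changes the energy by an explicit amount. Here there is no such identity, the free boundary need not be a graph, and the estimates must hold for all boundary data at once.

\subsection*{Outline of the proofs and plan of the paper}

By adapting to the weight at unit scale, a minimizer can gain an energy proportional to the length $r$ of its free boundary. A generic deformation loses this gain, which is much larger than the energy $r^{2/3}$ that we have to resolve. We therefore translate a long piece of the free boundary by a lattice vector and translate the cells around it by the same vector. The gain is then lost only near the two ends of the piece. The new weight has the same law as the old one, so the two minimal energies differ only by their fluctuations. This bounds the flux of $u-x\cdot e$ through every segment parallel to the free boundary. The flux bound replaces the Neumann condition of the linearized problem in \cite{DS}.

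Section \ref{s:prelim} collects the basic estimates, and Section \ref{s:shift} defines the shifts. In Section \ref{s:data} we show that only $\exp(C(\log r)^3)$ boundary data need to be considered. The flux estimate is proved in Section \ref{s:flux}. Sections \ref{s:upper}, \ref{s:lower} and \ref{s:rough} contain the proofs of Theorem \ref{t:upper}, Theorem \ref{t:lower} and Corollary \ref{c:rough}, respectively.

\section{Preliminaries}\label{s:prelim}

Unless stated otherwise, $C$ and $c$ denote positive constants depending only on $\Lambda$. The radius $r$ is always large, and we set
\[
\xi=Q-1,\qquad L=\log r,\qquad \eta=r^{-1/12},\qquad \psi(r)=r^{1/3}(\log r)^5 .
\]
Given a unit vector $e$, we use the coordinates $y_1=x\cdot e^\perp$, $y_2=x\cdot e$, and $\partial_1,\partial_2$ are the derivatives in these coordinates. We call $\{y_2=0\}$ the \emph{axis}, and we put $\Pi=\{y_2>0\}$ and $S_h=\{|y_2|\le h\}$. For a function $v\ge0$ on a disc $D$, let
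\[
w=v-y_2,\qquad \cE(v)=\int_{\Omega_v}|\nabla w|^2 .
\]
If $v$ is $(e,H)$-flat, then $|w|\le H$ on $\Omega_v$, and $\Omega_v$ agrees with $\Pi$ in $D\setminus S_H$. Since $J_1(v,D)=\cE(v)+2\int_D\partial_2v$, nonnegative functions $u,v$ with the same trace satisfy
\begin{equation}\label{e:identity}
J_Q(v,D)-J_Q(u,D)=\cE(v)-\cE(u)+\int_D\xi\,(1_{\Omega_v}-1_{\Omega_u}).
\end{equation}

We use the bounded differences inequalities \cite{BLM}. If $X$ is a function of at most $n$ independent variables, and changing one of them changes $X$ by at most $C_1$, then
\begin{equation}\label{e:conc}
\PP\big(|X-\EE X|\ge\tau\sqrt n\big)\le2e^{-2\tau^2/C_1^2},\qquad \Var X\le C_1^2\,n .
\end{equation}

The next lemma is contained in \cite[Sections 3 and 4]{AC}, where only \eqref{e:bounds} is assumed. Part (iii) follows by a Vitali covering from the estimate $cs\le\Delta u(B_s(x))\le Cs$ at points $x\in\Gamma_u$.

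\begin{lemma}\label{l:AC}
Let $u$ be a minimizer in $B_{2r}$ with $\Gamma_u\cap B_r\neq\emptyset$. Then $u$ is continuous, it is harmonic in $\Omega_u$, and:
\begin{enumerate}
\item[\rm(i)] $|\nabla u|\le C$ in $B_r$;
\item[\rm(ii)] $\sup_{B_s(x)}u\ge cs$ for $x\in\overline{\Omega_u}\cap B_r$ and $s\le r/2$;
\item[\rm(iii)] if $B_s(z)\subset B_r$ and $0<b\le s$, the $b$-neighborhood of $\Gamma_u\cap\overline{B_s(z)}$ has area at most $Cbs$.
\end{enumerate}
\end{lemma}

We also use the classical fact that a minimizer of $J_1$ in every disc of $\R^2$, with $0$ on its free boundary, has the form $(x\cdot e)^+$. It follows from the monotonicity formula of \cite{We} and the classification of planar cones; see \cite{Ve}.

\begin{lemma}\label{l:compact}
For every $\eps>0$ there is $\delta=\delta(\eps,\Lambda)\in(0,1)$ with the following property. Let $u$ be a minimizer in $B_{s/\delta}(z)$, with $z\in\Gamma_u$. Suppose that this disc is covered by squares of a grid of mesh at most $\delta s$, and that the mean of $\xi$ on each of them is at most $\delta$ in absolute value. Then, for some unit vector $\tilde e$,
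\[
\big((x-z)\cdot\tilde e-\eps s\big)^+\le u(x)\le\big((x-z)\cdot\tilde e+\eps s\big)^+\qquad\text{in } B_s(z).
\]
\end{lemma}

\begin{proof}
Assume that $z=0$ and $s=1$, and let $(u_j,Q_j)$ be counterexamples with $\delta_j\to0$. Then $Q_j\to1$ weakly-$*$ on bounded sets. By Lemma \ref{l:AC}, a subsequence of $u_j$ converges locally uniformly to a Lipschitz function $u$, harmonic in $\Omega_u$. By nondegeneracy, the sets $\overline{\Omega_{u_j}}$ accumulate only in $\overline{\Omega_u}$. The set $\Omega_u$ has positive lower density at its boundary points, so $|\partial\Omega_u|=0$. Thus $1_{\Omega_{u_j}}\to1_{\Omega_u}$ and $\nabla u_j\to\nabla u$ almost everywhere and boundedly, and $J_{Q_j}(u_j,B)\to J_1(u,B)$ for every disc $B$.

Let $v\ge0$ agree with $u$ outside $B_R$. Take a cutoff $0\le\chi\le1$, equal to $1$ on $B_R$ and supported in $B_{R+1}$. The functions $v_j=\chi v+(1-\chi)u_j$ converge to $v$ in $H^1(B_{R+1})$, and $\Omega_{v_j}\subset\Omega_v\cup(\Omega_{u_j}\setminus B_R)$. Comparing $u_j$ with $v_j$ gives $J_1(u,B_{R+1})\le J_1(v,B_{R+1})$. Since $0\in\partial\Omega_u$, we get $u=(x\cdot\tilde e)^+$. The convergence of $u_j$ and the statement on $\overline{\Omega_{u_j}}$ now give a contradiction.
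\end{proof}

For an integer $r$, let $b=\lfloor r^{1/4}\rfloor$, and call the squares $b(z+\square)$, $z\in\Z^2$, \emph{blocks}. Let $\mathcal B_r$ be the event that the mean of $\xi$ on each block meeting $B_{2r}$ is at most $\eta$ in absolute value. By \eqref{e:conc},
\[
\PP(\mathcal B_r^c)\le Cr^2\exp(-cr^{1/3}).
\]
On $\mathcal B_r$, every measurable set $A\subset B_{2r}$ satisfies
\begin{equation}\label{e:block}
\Big|\int_A\xi\Big|\le\eta|A|+\Lambda\big|\{x:\dist(x,\partial A)\le2b\}\big| .
\end{equation}
We will use this together with the fact that $b\le\eta H$ when $H\ge r^{1/3}$.

\begin{lemma}[Caccioppoli inequality]\label{l:cacc}
Let $v$ be $(e,H)$-flat in a disc $D$, and suppose that it minimizes $J_Q(\cdot,D)$ among the $(e,H)$-flat functions with the same trace. If $z$ lies on the axis, $s\ge H$ and $B_{2s}(z)\subset D$, then
\begin{equation}\label{e:cacc1}
\int_{\Omega_v\cap B_s(z)}|\nabla w|^2\le CHs .
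\end{equation}
If moreover $D=B_r$, $v$ is a minimizer in $B_{2r}$, $H\ge r^{1/3}$ and $\mathcal B_r$ holds, then
\begin{equation}\label{e:cacc2}
\int_{\Omega_v\cap B_s(z)}|\nabla w|^2\le C(H^2+\eta Hs).
\end{equation}
\end{lemma}

\begin{proof}
Take a smooth $g$ with $0\le g\le H$ and $|\nabla g|\le2H/s$, equal to $0$ on $B_s(z)$ and to $H$ outside $B_{2s}(z)$. The functions $\min\{v,(y_2+g)^+\}$ and $\max\{v,(y_2-g)^+\}$ are admissible competitors. By \eqref{e:identity},
\[
\int_{\Omega_v\cap\{w>g\}}|\nabla w|^2\le\int|\nabla g|^2-\int_{A_1}\xi,\qquad
\int_{\Omega_v\cap\{w<-g\}}|\nabla w|^2\le\int|\nabla g|^2+\int_{A_2}\xi,
\]
where $A_1=\Omega_v\cap\{y_2\le-g\}$ and $A_2=(D\cap\{y_2>g\})\setminus\Omega_v$. Both sets lie in $B_{2s}(z)\cap S_H$, and $\int|\nabla g|^2\le CH^2$. This proves \eqref{e:cacc1}, and hence \eqref{e:cacc2} for $s\le4H$.

For $s\ge4H$, the sets $\{y_2=\pm g\}$ are $1$-Lipschitz graphs, and each $\partial A_i$ is contained in the union of $\Gamma_v$ and one of them. Then \eqref{e:block} and Lemma \ref{l:AC}(iii) give $|\int_{A_i}\xi|\le C(\eta Hs+bs)\le C\eta Hs$.
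\end{proof}

\section{Shifting the weight and the free boundary}\label{s:shift}

Let $e_1,e_2$ be the standard basis of $\R^2$. The class of weights \eqref{e:model} is preserved by the symmetries of the lattice, so we always assume that
\[
\kappa:=e\cdot e_2\ge1/\sqrt2 .
\]
For the other directions, $e_2$ is replaced by $-e_2$ or $\pm e_1$ in all the definitions below.

A \emph{column shift} is a map
\[
T(x)=x+t\,1_I(x_1)\,e_2,
\]
where $t\in\Z$ and $I=[i,j)$ has integer endpoints. It permutes the cells by translations. Hence \emph{$\xi\circ T$ and $\xi\circ T^{-1}$ have the same law as $\xi$}. For a set $A$ such that $A\triangle\Pi$ is bounded, let
\[
N_\xi(A)=\int_{\R^2}\xi\,(1_A-1_\Pi).
\]
A change of variables gives
\begin{equation}\label{e:cocycle}
N_\xi(TA)=N_{\xi\circ T}(A)+N_\xi(T\Pi).
\end{equation}
The function $\EE\xi$ is $\Z^2$-periodic with zero mean, and $T\Pi\triangle\Pi$ lies between the axis and its translate by $te_2$ over whole columns. Therefore
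\begin{equation}\label{e:centered}
\EE N_\xi(T\Pi)=0 .
\end{equation}

We now approximate $T$ by a bi-Lipschitz map. Let $D$ be a disc of radius $10\ell$ centered at a point $(a_0,0)$ of the axis, with $\ell$ large. Fix $[a_1,a_2]\subset[a_0-\ell,a_0+\ell]$, an integer $t$, and numbers $H\ge1$ and $\lambda$ such that
\begin{equation}\label{e:lambda}
\max\{4H,\,C_0|t|\}\le\lambda\le\ell/2,
\end{equation}
where $C_0$ is a large absolute constant. We label each line parallel to $e_2$ by the coordinate $p=y_1$ of its intersection with the axis. Let $T$ be the column shift by $t$ on all the unit columns contained in $\{a_1\le p\le a_2\}$.

Fix an even smooth mollifier $\rho\ge0$ supported in $[-1,1]$, and write $\rho_\mu(s)=\mu^{-1}\rho(s/\mu)$. Fix also a smooth $0\le\chi\le1$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. We define
\[
\varphi=1_{[a_1,a_2]}*\rho_\lambda,\qquad
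\zeta(y)=t\,\chi(y_2/\ell)\,\big(1_{[a_1,a_2]}*\rho_{\max\{\lambda,|y_2|\}}\big)(y_1),\qquad
\Psi(x)=x+\zeta(x)e_2 .
\]
Then $\zeta$ is supported in $\{|y_1-a_0|\le2\ell,\ |y_2|\le\ell\}$, it equals $t\varphi(y_1)$ in $S_\lambda$, and
\begin{equation}\label{e:gradzeta}
|\nabla\zeta(y)|\le\sum_{i=1,2}\frac{C|t|}{\lambda+|y-(a_i,0)|}\le\frac12,\qquad \int|\nabla\zeta|^2\le Ct^2\log\ell .
\end{equation}
In particular, $\Psi$ is a bi-Lipschitz homeomorphism of $D$, equal to the identity near $\partial D$.

\begin{lemma}\label{l:shift}
With the notation above, the following holds.
\begin{enumerate}
\item[\rm(i)] If $A\triangle\Pi\subset S_H$, then $\Psi(A)$ and $T(A)$ agree with $\Pi$ outside $S_{H+|t|}$, and they agree with each other outside the two slabs $\{|p-a_i|\le2\lambda\}$.
\item[\rm(ii)] Let $0\le v\in H^1(D)$ satisfy $\int_{\Omega_v\cap B_s((a_i,0))}|\nabla w|^2\le E_1+E_2s$ for $\lambda\le s\le4\ell$ and $i=1,2$. Then
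\[
\cE(v\circ\Psi^{-1})-\cE(v)\le-2\kappa\int_{\Omega_v}\nabla w\cdot\nabla\zeta+Ct^2\log\ell+C|t|\Big(\frac{E_1}{\lambda}+E_2\log\ell\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Both maps move points by at most $|t|$, and both are increasing bijections of each line parallel to $e_2$. On such a line, $|y_1-p|\le|y_2|$. If the line lies outside the two slabs, it follows that $\Psi=T$ on its intersection with $S_H$. By monotonicity, $\Psi(A)$ and $T(A)$ then agree on the whole line. This proves (i).

For (ii), note that $(v\circ\Psi^{-1}-y_2)\circ\Psi=w-\kappa\zeta$. Changing variables,
\[
\cE(v\circ\Psi^{-1})\le\int_{\Omega_v}(1+C|\nabla\zeta|)\,|\nabla w-\kappa\nabla\zeta|^2
\le\cE(v)-2\kappa\int_{\Omega_v}\nabla w\cdot\nabla\zeta+C\int|\nabla\zeta|^2+C\int_{\Omega_v}|\nabla\zeta||\nabla w|^2 .
\]
We estimate the last two terms by \eqref{e:gradzeta}, summing over dyadic annuli around the points $(a_i,0)$.
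\end{proof}

\section{Concentration for all boundary data}\label{s:data}

In this section $r$ is a large integer. Let $\mathcal U_r$ be the set of functions $u$ with $\Gamma_u\cap\overline{B_1}\ne\emptyset$ that are minimizers in $B_{2r}$ for \emph{some} weight satisfying \eqref{e:bounds}. This set is deterministic.

\begin{lemma}\label{l:net}
There is a set $\mathcal N_r$ of at most $\exp(CL^3)$ pairs $(\sigma,g)$, where $\sigma\in[r/2,3r/4]$ and $g\ge0$ is Lipschitz on $\partial B_\sigma$, such that for every $u\in\mathcal U_r$ some $(\sigma,g)\in\mathcal N_r$ satisfies
\begin{equation}\label{e:close}
\|u-g\|_{H^1(\partial B_\sigma)}\le r^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $u\in\mathcal U_r$ and $\delta=r^{-8}$. Let $d(x)$ be $\dist(x,\Gamma_u)$ truncated below at $\delta$ and above at $r/8$. By Lemma \ref{l:AC}(iii), $\int_{B_{7r/8}}d^{-1}\le CrL$. Since $d$ is $1$-Lipschitz and $d\ge\delta$, there is $\sigma\in\delta\Z\cap[r/2,3r/4]$ such that $\int_{\partial B_\sigma}d^{-1}\le CL$.

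Partition $\partial B_\sigma$ into the maximal dyadic arcs $\gamma$ whose length satisfies $|\gamma|\le\frac1{10}\min_\gamma d$. By maximality, $d\le22|\gamma|$ on $\gamma$. Hence there are at most $CL$ arcs, each of length at least $\delta/22$. Call an arc \emph{bad} if its midpoint is within distance $\delta$ of $\Gamma_u$. The bad arcs have total length at most $CL\delta$.

If $\gamma$ is not bad, the disc of radius $10|\gamma|$ around its midpoint lies in $B_r\setminus\Gamma_u$. In this disc, $\partial_{x_1}u-i\partial_{x_2}u$ is holomorphic and bounded by $C$. Rescale the disc to unit radius. The first $\lceil8L\rceil$ Taylor coefficients, rounded to multiples of $\delta$, determine $\nabla u$ on $\gamma$ up to $C\delta$.

We record $\sigma$, the partition, the list of bad arcs, the rounded coefficients, and $u(\sigma e_1)$ rounded to a multiple of $\delta$. This takes at most $CL^3$ binary digits. If $u$ and $\tilde u$ have the same record, their tangential derivatives differ by at most $C$ on the bad arcs and by at most $C\delta$ on the others. Thus
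\[
\|u-\tilde u\|^2_{H^1(\partial B_\sigma)}\le C(L\delta+r^3\delta^2)\le r^{-4}.
\]
We obtain $\mathcal N_r$ by choosing one trace for each record that occurs.
\end{proof}

Let $\mathcal D_r$ be a set of $8r$ equally spaced unit vectors. A function that is $(e,h)$-flat in $B_r$ is $(e',h+1)$-flat there for some $e'\in\mathcal D_r$. Given $e\in\mathcal D_r$, an integer $H\in[1,r]$ and $(\sigma,g)\in\mathcal N_r$, we define
\begin{gather*}
F_\xi(v)=J_1(v,B_\sigma)+\int_{B_\sigma\cap S_{2H}}\xi\,(1_{\Omega_v}-1_\Pi),\qquad G(\xi)=\inf_{v\in\mathcal A}F_\xi(v),\\
\mathcal A=\Big\{0\le v\in H^1(B_\sigma):\ v=g\text{ on }\partial B_\sigma,\ \ \big|(\Omega_v\triangle\Pi)\cap B_\sigma\setminus S_{2H}\big|\le5\Big\}.
\end{gather*}
We discard the parameters for which the deterministic class $\mathcal A$ is empty.

Let $\mathcal G_r$ be the event that $\mathcal B_r$ holds and that
\begin{equation}\label{e:good}
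\big|G(\xi\circ T^{-1})-G(\xi)\big|+\big|N_\xi(T^{-1}\Pi)\big|\le L^2\sqrt{rH}
\end{equation}
for all these parameters and all column shifts with $I\subset[-r,r]$ and $|t|\le H$.

Each of $G(\xi)$, $G(\xi\circ T^{-1})$ and $N_\xi(T^{-1}\Pi)$ depends on at most $CrH$ cells, and changes by at most $2\Lambda$ when one cell is changed. The first two have the same mean, and the third has mean zero by \eqref{e:centered}. By \eqref{e:conc} and a union bound over $\exp(CL^3)$ choices,
\begin{equation}\label{e:probgood}
\PP(\mathcal G_r^c)\le C\exp(-cL^4).
\end{equation}

\begin{lemma}\label{l:compare}
Suppose that $\mathcal G_r$ holds, and let $e,H,T$ be as in \eqref{e:good}. Let $u\in\mathcal U_r$ be a minimizer for $Q$ in $B_{2r}$ that is $(e,H)$-flat in $B_r$, and let $(\sigma,g)\in\mathcal N_r$ satisfy \eqref{e:close}. Let $v\ge0$ have the same trace as $u$ on $\partial B_\sigma$, with $\int_{B_\sigma}|\nabla v|^2\le Cr^2$ and $\Omega_v=\Pi$ in $B_\sigma\setminus S_{2H}$. Then
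\[
F_{\xi\circ T^{-1}}(v)\ge F_\xi(u)-L^2\sqrt{rH}-C .
\]
\end{lemma}

\begin{proof}
Let $h(x)=(g-u)(\sigma x/|x|)\,\big(1-r(\sigma-|x|)\big)^+$. It is supported in an annulus of area less than $5$, and $\int|\nabla h|^2\le Cr^{-3}$ by \eqref{e:close}. Suppose that $f\ge0$ and $\int_{B_\sigma}|\nabla f|^2\le Cr^2$. Replacing $f$ by $(f\pm h)^+$ then increases each of $J_Q$, $F_\xi$ and $F_{\xi\circ T^{-1}}$ by at most $C$.

Since $(v+h)^+\in\mathcal A$, we get $G(\xi\circ T^{-1})\le F_{\xi\circ T^{-1}}(v)+C$. Likewise $(u+h)^+\in\mathcal A$, so $G(\xi)\le Cr^2$.

Now take $f\in\mathcal A$ with $F_\xi(f)\le G(\xi)+1$. Then $\int_{B_\sigma}|\nabla f|^2\le Cr^2$, and $(f-h)^+$ has the trace of $u$. By minimality, $J_Q(u,B_\sigma)\le J_Q(f,B_\sigma)+C$. The difference $J_Q(\cdot,B_\sigma)-F_\xi$ equals $\int_{B_\sigma\cap\Pi}\xi$ at $u$, and it is within $5\Lambda$ of this number at $f$. Therefore $F_\xi(u)\le G(\xi)+C$, and \eqref{e:good} completes the proof.
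\end{proof}

\section{The flux estimate}\label{s:flux}

Throughout this section we assume the following.
\begin{itemize}
\item[(F)] The integer $r$ is large and $\mathcal G_r$ holds. The function $u$ is a minimizer in $B_{2r}$ with $\Gamma_u\cap\overline{B_1}\ne\emptyset$. It is $(e,H)$-flat in $B_r$, where $e\in\mathcal D_r$ and $H$ is an integer with $\psi(r)\le H\le r/100$.
\end{itemize}
The function $w=u-y_2$ is then harmonic and bounded by $H$ in $B_r\cap\{y_2>H\}$.

\begin{proposition}\label{p:flux}
Let $[a_1,a_2]\subset[-r/10,r/10]$ and $4H\le\lambda\le\min\{r/20,L^4H\}$. Then $\varphi=1_{[a_1,a_2]}*\rho_\lambda$ satisfies
\[
\Big|\int_\R\varphi(y_1)\,\partial_2w(y_1,2H)\,dy_1\Big|\le CH\sqrt{H/\lambda}\,.
\]
\end{proposition}

\begin{proof}
We use Section \ref{s:shift} with $D=B_r$, $\ell=r/10$ and $t=\pm\lceil HL^{-3}\rceil$, so that \eqref{e:lambda} holds. Note that $\zeta$ is supported in $B_{r/4}$. Choose $(\sigma,g)$ as in Lemma \ref{l:net}, and let
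\[
v=u\circ\Psi^{-1},\qquad A=(\Omega_u\cap B_\sigma)\cup(\Pi\setminus B_\sigma).
\]

\noindent{\bf Step 1. The energy comparison.} Lemma \ref{l:compare} applies to $v$. By \eqref{e:identity} for $J_1$, it reads
\[
\cE(v)-\cE(u)+N_{\xi\circ T^{-1}}(\Psi A)-N_\xi(A)\ge-L^2\sqrt{rH}-C .
\]
By \eqref{e:cocycle} applied to $T^{-1}$, we have $N_{\xi\circ T^{-1}}(\Psi A)=N_\xi(T^{-1}\Psi A)-N_\xi(T^{-1}\Pi)$. Using \eqref{e:good}, we obtain
\begin{equation}\label{e:step1}
\cE(v)-\cE(u)+\int\xi\,(1_{T^{-1}\Psi A}-1_A)\ge-CL^2\sqrt{rH}.
\end{equation}

\noindent{\bf Step 2. The two ends.} By Lemma \ref{l:shift}(i), the integrand in \eqref{e:step1} vanishes outside
\[
P=S_{3H}\cap\big(\{|p-a_1|\le2\lambda\}\cup\{|p-a_2|\le2\lambda\}\big),\qquad\text{where } |P|\le CH\lambda .
\]
Let $\Gamma'$ be the part of $\Gamma_u$ in the two discs $B_{3\lambda}((a_i,0))$. The boundaries of $A\cap P$ and $(T^{-1}\Psi A)\cap P$ are contained in the union of $\partial P$, two segments of length $CH$, and the sets $\Gamma'$, $\Psi(\Gamma')$ and $\Psi(\Gamma')-te_2$. By Lemma \ref{l:AC}(iii), the $2b$-neighborhood of this union has area at most $Cb\lambda$. Hence \eqref{e:block} gives
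\[
\Big|\int\xi\,(1_{T^{-1}\Psi A}-1_A)\Big|\le C\eta H\lambda .
\]

\noindent{\bf Step 3. The first variation.} By \eqref{e:cacc2}, Lemma \ref{l:shift}(ii) applies with $E_1=CH^2$ and $E_2=C\eta H$. Together with the previous steps, it yields
\[
\frac1{|t|}\int_{\Omega_u}\nabla w\cdot\nabla\zeta\le C\Big(|t|L+\frac{H^2}\lambda+\eta HL+\frac{\eta H\lambda}{|t|}+\frac{L^2\sqrt{rH}}{|t|}\Big).
\]
The first, third and fourth terms on the right are at most $CHL^{-2}$, because $\eta$ is a negative power of $r$. The last one is at most $HL^5\sqrt{r/H^3}$, which is at most $HL^{-2}$ because $H\ge\psi(r)$. Also $L^{-2}\le\sqrt{H/\lambda}$. Changing the sign of $t$ changes the sign of $\zeta$, so
\begin{equation}\label{e:step3}
\Big|\int_{\Omega_u}\nabla w\cdot\nabla\zeta\Big|\le C|t|H\sqrt{H/\lambda}\,.
\end{equation}

We split this integral at $y_2=2H$. Since $w$ is harmonic above this level, the upper part equals $-t\int\varphi\,\partial_2w(\cdot,2H)$. In the lower part, $\nabla\zeta=t\varphi'e^\perp$ is bounded by $C|t|/\lambda$, and its support meets $\Omega_u$ only inside two boxes of area $CH\lambda$. By the Cauchy--Schwarz inequality, \eqref{e:cacc2} and $\eta\lambda\le H$, the lower part is at most
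\[
C\frac{|t|}\lambda\sqrt{H\lambda}\,\sqrt{H^2+\eta H\lambda}\le C|t|H\sqrt{H/\lambda}
\]
in absolute value. The conclusion now follows from \eqref{e:step3}.
\end{proof}

\begin{corollary}\label{c:pointwise}
If $|y_1|\le r/40$ and $16H\le y_2\le r/40$, then
\[
|\partial_2w(y)|\le C\,\frac H{y_2}\bigg(\Big(\frac H{y_2}\Big)^{1/4}+\frac1{L^2}+\frac{y_2^2}{r^2}\bigg).
\]
\end{corollary}

\begin{proof}
Let $\ell=r/10$, $\lambda=\min\{\sqrt{Hy_2},L^4H\}$ and $f=\partial_2w$. Let $f_\lambda$ be the convolution of $f$ with $\rho_\lambda$ in the first variable. For $|z_1|\le r/2$ and $2H\le z_2\le r/4$, interior estimates give $|f(z)|\le CH/z_2$ and $|\nabla f(z)|\le CH/z_2^2$. In particular,
\[
|f(y)-f_\lambda(y)|\le CH\lambda/y_2^2 .
\]

Let $k$ be the Poisson extension to $\{z_2>2H\}$ of $1_{[-\ell,\ell]}f_\lambda(\cdot,2H)$. By Proposition \ref{p:flux}, this boundary datum has a primitive bounded by $CH\sqrt{H/\lambda}$. Integrating by parts against the Poisson kernel gives
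\[
|k(z)|\le\frac{CH\sqrt{H/\lambda}}{z_2-2H}.
\]

Consider the upper half-disc of radius $\ell$ centered at $(0,2H)$. There the function $f_\lambda-k$ is bounded and harmonic, it vanishes on the flat side, and $|f_\lambda-k|\le CH/(z_2-2H)$. We reflect it oddly and use the Poisson formula in the concentric disc of radius $3\ell/4$. The values of the kernel with pole $y$ at a boundary point $z$ and at its reflection differ by at most $Cy_2(z_2-2H)/\ell^3$. Hence $|f_\lambda(y)-k(y)|\le CHy_2/r^2$.

We add the three estimates and note that $\lambda/y_2\le(H/y_2)^{1/2}$ and $\sqrt{H/\lambda}\le(H/y_2)^{1/4}+L^{-2}$.
\end{proof}

\section{Improvement of flatness. Proof of Theorem \ref{t:upper}}\label{s:upper}

\begin{proposition}\label{p:iof}
Let $\alpha\in(0,1)$. There are an integer $M$ and constants $\eps_0\in(0,1)$ and $r_0$, depending on $\Lambda$ and $\alpha$, such that the following holds. Let $r\ge r_0$ be an integer for which $\mathcal G_r$ holds. Let $u$ be a minimizer in $B_{2r}$ with $\Gamma_u\cap\overline{B_1}\ne\emptyset$ and $\Fl(u,r)\le\eps_0r$. Then
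\[
\Fl(u,r/M)\le M^{-1-\alpha}\max\{\Fl(u,r),\psi(r)\}.
\]
\end{proposition}

\begin{proof}
We will choose $M\ge200$, then $K\ge16$, then $\eps_0$, and finally $r_0$. The constants $C$ do not depend on these choices. Let $m=\max\{\Fl(u,r),\psi(r)\}$. There are $e\in\mathcal D_r$ and an integer $H\in[m,2m]$ such that $u$ is $(e,H)$-flat in $B_r$. Put
\[
r'=r/M,\qquad\omega=K^{-1/4}+L^{-1}+M^{-2}.
\]
For $r_0$ large we have $H\le2\eps_0r$. For $\eps_0$ small, (F) holds and $KH\le r'$.

\medskip\noindent{\bf Step 1. Above the height $KH$.} Let $|y_1|\le r'$ and $KH\le y_2\le2r'$. Integrating the bound of Corollary \ref{c:pointwise} in the second variable gives
\[
|w(y_1,y_2)-w(y_1,2r')|\le CH\omega .
\]
The same corollary gives $|\partial_2w|\le CH\omega/r'$ in the disc of radius $r'$ around $(y_1,2r')$. Therefore $|\partial_1^2w|=|\partial_2^2w|\le CH\omega/(r')^2$ at $(y_1,2r')$. Setting $\gamma=w(0,2r')$ and $\beta=\partial_1w(0,2r')$, we get $|\beta|\le CH/r'$ and
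\begin{equation}\label{e:affine}
|w(y)-\gamma-\beta y_1|\le CH\omega
\end{equation}
for these values of $y$.

\medskip\noindent{\bf Step 2. Below the height $KH$.} Fix $|y_1|\le r'$. By flatness, there is a point $z\in\Gamma_u$ on the segment $\{y_1\}\times[-H,H]$. We apply Lemma \ref{l:compact} at $z$, with $s=K^2H$ and $\eps=K^{-3}$. Its hypotheses follow from $\mathcal B_r$ when $\eps_0$ is small and $r_0$ is large. On $\overline{\Omega_u}\cap B_s(z)$ we then have
\[
|u-(x-z)\cdot\tilde e|\le H/K,\qquad |u-(x-z)\cdot e|\le2H .
\]
This set contains a disc of radius $s/4$, so $|\tilde e-e|\le C/K^2$. Since $w(x)-w(z)=u(x)-(x-z)\cdot e$, it follows that $|w-w(z)|\le CH/K$ on $\overline{\Omega_u}\cap B_{2KH}(z)$. Comparing with the point $(y_1,KH)$, we find that \eqref{e:affine} holds on all of $\overline{\Omega_u}\cap B_{r'}$.

\medskip\noindent{\bf Step 3. The new direction.} Evaluating \eqref{e:affine} at a point of $\Gamma_u\cap\overline{B_1}$ gives $|\gamma|\le CH\omega$. Let $e'=(e+\beta e^\perp)/\sqrt{1+\beta^2}$. In $B_{r'}$ we have $|y_2+\beta y_1-x\cdot e'|\le\beta^2r'\le CH/K$. Hence
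\[
|u-x\cdot e'|\le H':=CH\omega\qquad\text{on }\overline{\Omega_u}\cap B_{r'} .
\]
Since $\alpha<1$, we can choose $M$, $K$ and $r_0$ so that $H'\le\frac12M^{-1-\alpha}H$ and $e\cdot e'\ge\frac12$. The convex set $B_{r'}\cap\{x\cdot e'>H'\}$ does not meet $\Gamma_u$, and it contains the point $r'e/2\in\Omega_u$. So it is contained in $\Omega_u$. Thus $u$ is $(e',H')$-flat in $B_{r'}$, and $H'\le M^{-1-\alpha}m$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:upper}]
Here the constants also depend on $\alpha$. We increase $r_0$ so that $\psi(r)/r$ is decreasing and at most $\eps_0$ for $r\ge r_0/M$. Let $r_*$ be the least integer $n\ge r_0$ such that $\mathcal G_r$ holds for all integers $r\ge n$. Then \eqref{e:tail} follows from \eqref{e:probgood}.

Let $R\ge2r_*$. Let $\delta$ be given by Lemma \ref{l:compact} for $\eps=\eps_0/4$, and let $s_0$ be the largest power of $M$ with $s_0\le\delta R/4$. If $r_0$ is large, the event $\mathcal B_{\lceil R\rceil}$ allows us to apply that lemma at a point of $\Gamma_u\cap\overline{B_1}$, with $s=2s_0$. It gives $\Fl(u,s_0)\le\eps_0s_0$. In particular, $\Fl(u,s_0)\le\min\{\Fl(u,R),R\}$.

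Let $s_k=M^{-k}s_0$. Since $\psi(s_k)\le M\psi(s_{k+1})$, Proposition \ref{p:iof} and induction give
\[
\Fl(u,s_k)\le\max\big\{M^{-k(1+\alpha)}\Fl(u,s_0),\ \psi(s_k)\big\}\le\eps_0s_k
\]
as long as $s_k\ge r_*$. As $\Fl(u,\cdot)$ is nondecreasing and $s_0\ge cR$, the theorem follows for $r_*\le r\le s_0$. For $s_0\le r\le R/2$, it follows from monotonicity and the bound $\Fl(u,R/2)\le CR$ given by Lemma \ref{l:AC}(i).
\end{proof}

\section{The lower bound. Proof of Theorem \ref{t:lower}}\label{s:lower}

In this section the constants also depend on $\varsigma$. Let $r$ be a large integer, fix $e\in\mathcal D_r$, and set
\[
H=\lceil2r^{1/3}L^{-3}\rceil,\qquad\ell=rL^{-4},\qquad t=-KH,\qquad\phi_\pm=(y_2\pm H)^+ .
\]
Here $K\ge4$ is an integer constant chosen below. Let $D$ be a disc of radius $10\ell$ centered at a point $(a_0,0)$ of the axis. Let $T$, $\zeta$ and $\Psi$ be as in Section \ref{s:shift}, with $[a_1,a_2]=[a_0-\ell,a_0+\ell]$ and $\lambda=C_0|t|$.

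For $v\ge0$ on $D$, let $A_v=\Omega_v\cup(\Pi\setminus D)$. We define
\[
G_0(\xi)=\min\big\{\cE(v)+N_\xi(A_v):\ \phi_-\le v\le\phi_+\text{ in }D,\ \ v=\phi_-\text{ on }\partial D\big\}.
\]
By \eqref{e:identity}, this amounts to minimizing $J_Q(\cdot,D)$ in the same class. The minimum is therefore attained, by the direct method.

\begin{lemma}\label{l:obstruct}
If there is an $(e,H)$-flat minimizer in $D$, with any trace, then
\begin{equation}\label{e:necessary}
G_0(\xi)\le G_0(\xi\circ T)+N_\xi(T\Pi)+Ct^2L^2,
\end{equation}
where $C$ does not depend on $K$.
\end{lemma}

\begin{proof}
Let $u$ be such a minimizer. Let $v$ attain $G_0(\xi\circ T)$, and put $w=v-y_2$ and $v'=v\circ\Psi^{-1}$. Since $\zeta\le0$, we have $v'\ge\phi_-$, with equality on $\partial D$. The function $\max\{u,v'\}$ has the trace of $u$, and
\[
J_Q(\max\{u,v'\},D)+J_Q(\min\{u,v'\},D)=J_Q(u,D)+J_Q(v',D).
\]
So $J_Q(\min\{u,v'\},D)\le J_Q(v',D)$. As $\min\{u,v'\}$ is admissible for $G_0$, we deduce that
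\begin{equation}\label{e:lower1}
G_0(\xi)\le\cE(v')+N_\xi(\Psi A_v).
\end{equation}
By Lemma \ref{l:shift}(i), $|\Psi A_v\triangle TA_v|\le Ct^2$. Hence \eqref{e:cocycle} gives
\begin{equation}\label{e:lower2}
N_\xi(\Psi A_v)\le N_{\xi\circ T}(A_v)+N_\xi(T\Pi)+Ct^2 .
\end{equation}

It remains to estimate $\cE(v')-\cE(v)$. The bound \eqref{e:cacc1} holds for $v$. Moreover, $w$ is harmonic in $D\cap\{y_2>H\}$, since harmonic replacement in a disc contained in this set preserves the constraints. Thus $|\nabla w|\le CH/y_2$ on the part of the support of $\zeta$ where $y_2\ge2H$. By \eqref{e:gradzeta},
\[
\int_{\{y_2>2H\}}|\nabla w||\nabla\zeta|\le C|t|HL^2 .
\]
In $\Omega_v\cap S_{2H}$, we use dyadic annuli of radii $s\ge\lambda$ around the points $(a_i,0)$. By \eqref{e:gradzeta}, \eqref{e:cacc1} and the Cauchy--Schwarz inequality, each annulus contributes at most $C(|t|/s)\sqrt{Hs}\sqrt{Hs}=C|t|H$ to $\int|\nabla w||\nabla\zeta|$. There are at most $CL$ such annuli. Lemma \ref{l:shift}(ii), with $E_1=0$ and $E_2=CH$, now gives $\cE(v')\le\cE(v)+Ct^2L^2$. We conclude by \eqref{e:lower1} and \eqref{e:lower2}.
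\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:lower}]
We first show that \eqref{e:necessary} fails with probability at least $1/8$.

The variable $Y=N_\xi(T\Pi)$ is a sum of independent, uniformly bounded contributions from the cells, and $\EE Y=0$ by \eqref{e:centered}. The region $T\Pi\triangle\Pi$ contains at least $c\ell|t|$ whole cells, so $\Var Y\ge c\,\varsigma^2\ell|t|$. By the Berry--Esseen theorem, there is $c_1>0$, independent of $K$, such that for large $r$
\[
\PP\big(Y\le-c_1\sqrt{\ell|t|}\big)\ge\tfrac14 .
\]
The variables $G_0(\xi)$ and $G_0(\xi\circ T)$ have the same law, and each depends on at most $C\ell H$ cells. By \eqref{e:conc} and Chebyshev's inequality,
\[
\PP\Big(|G_0(\xi)-G_0(\xi\circ T)|\ge\tfrac{c_1}2\sqrt{\ell|t|}\Big)\le\frac{CH}{|t|}=\frac CK\le\frac18,
\]
once $K$ is fixed large enough. Thus, with probability at least $1/8$,
\[
G_0(\xi)-G_0(\xi\circ T)-Y\ge\tfrac{c_1}2\sqrt{\ell|t|}.
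\]
Our choice of $H$ and $\ell$ gives $t^2L^2/\sqrt{\ell|t|}\le CK^{3/2}L^{-1/2}$. So, for large $r$, the last inequality contradicts \eqref{e:necessary}.

Whether \eqref{e:necessary} holds depends only on the cells that meet $D$. We can place $cL^4$ such discs along the axis inside $B_r$, at mutual distance greater than $2$. The corresponding events are independent. By Lemma \ref{l:obstruct} and a union bound over $e\in\mathcal D_r$, there is an event of probability at least
\[
1-8r\,(7/8)^{cL^4}
\]
on which no minimizer in $B_r$ is $(e,H)$-flat for any $e\in\mathcal D_r$. On this event, every minimizer in $B_s$ with $r\le s<r+1$ satisfies
\[
\Fl(u,s)\ge\Fl(u,r)\ge H-1\ge s^{1/3}(\log s)^{-3}.
\]
We let $r_*$ be the least large integer from which on all these events hold. It satisfies \eqref{e:tail}.
\end{proof}

\section{Roughness of the free boundary. Proof of Corollary \ref{c:rough}}\label{s:rough}

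Here the constants depend on $\Lambda$, $\varsigma$ and $\theta$. Choose $\alpha<1$ such that $\theta(\frac23+\alpha)\le\alpha$. Let $r_*$ be the square of the maximum of a large constant and the radii in Theorems \ref{t:upper} and \ref{t:lower}. It still satisfies \eqref{e:tail}.

Let $r_*\le r\le R^\theta$. Then $r^{1+\alpha}R^{-\alpha}\le r^{1/3}$. By Theorem \ref{t:upper}, $u$ is $(e,H)$-flat in $B_r$ for some $e$, with $H=C\psi(r)$. Hence $W(u,r)\le2H$, which is the upper bound.

For the lower bound, let $h=W(u,r)+1$. Since $\Gamma_u$ meets $\overline{B_1}$, there is a unit vector $e'$, with $e\cdot e'\ge0$, such that $\Gamma_u\cap B_r\subset\{|x\cdot e'|\le h\}$. By flatness, $\Gamma_u$ contains a point $z$ with $z\cdot e^\perp=r/2$ and $|z\cdot e|\le H$. It follows that $|e-e'|\le CH/r$, so $u$ is $(e',CH)$-flat in $B_r$.

We now use the coordinates associated with $e'$. By connectedness, $u>0$ in $B_r\cap\{y_2>h\}$ and $u=0$ in $B_r\cap\{y_2\le-h\}$. By Lemma \ref{l:AC}(i), $|w|\le Ch$ in $B_{r/2}\cap S_h$. In $B_{r/2}\cap\{y_2>h\}$, the function $w$ is harmonic and bounded by $CH$. The maximum principle then gives $|w|\le Ch+CHy_2/r$ in $B_{r/4}\cap\{y_2>h\}$. Consequently,
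\[
\Fl(u,s)\le C\,(h+Hs/r)\qquad\text{for } s\le r/4 .
\]
We take $s=rL^{-13}$. Since $s\ge\sqrt r$, Theorem \ref{t:lower} applies in $B_s$ and yields
\[
r^{1/3}L^{-22/3}\le\Fl(u,s)\le Ch+Cr^{1/3}L^{-8}.
\]
As $22/3<8$ and $r$ is large, we conclude that $W(u,r)\ge r^{1/3}L^{-8}$. \qed

\end{document}
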